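\documentclass[a4paper,12pt]{amsart}
\usepackage{hyperref,latexsym,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Cubic and quartic integrals of natural systems]
{Cubic and quartic integrals of natural systems via cubic surfaces
and curves of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study natural Hamiltonian systems on surfaces with an integral of
degree three or four in momenta. We show that every cubic surface
carries a system with a cubic integral, and that the theta divisor
of every plane quartic carries a system with a quartic integral.
Conversely, with no ansatz for the metric, we classify locally all
systems whose potential belongs to a nondegenerate linear family, as
it does for the tops of Goryachev--Chaplygin and Kovalevskaya. In
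degree three only cubic surfaces occur. In degree four there are
three explicit families, attached to curves of genus three. Convex
ovals of real cubic surfaces and real theta divisors give new
analytic integrable systems and geodesic flows on the 2-sphere, with
no integrals of smaller degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\rho$ be a Riemannian metric on a connected surface $M$, let
$T=\frac12|p|^2$ be its kinetic energy, and let $V$ be a function on
$M$. We ask when the natural system $H=T+V$ has an integral which is
a polynomial of degree $n$ in momenta. By the Maupertuis principle
such an integral yields one for the geodesic flow of every metric
$(h-V)\rho$. For geodesic flows the question reduces to a
quasi-linear system, whose elliptic regions on the 2-torus were
described for $n=3,4$ by Bialy and Mironov \cite{BM}. A natural
system is a straight line of solutions of this quasi-linear system.

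The cases $n=1,2$ are classical: they correspond to a symmetry and
to separation of variables. On closed surfaces of genus greater than
one there are no nontrivial polynomial integrals \cite{Kol}. For
$n=3,4$ there is a long list of examples, which begins with the tops
of Goryachev--Chaplygin and Kovalevskaya (see \cite{BKF}, and
\cite{Hi} for flat metrics). Further examples were found by
Selivanova, Hadeler, Yehia, Dullin, Matveev, Tsiganov and Valent
\cite{Sel,HS,Y1,Y2,DM,Ts,Val}, and for geodesic flows by Kiyohara
\cite{Ki}. They come either from mechanics or from an ansatz,
usually with a rotationally symmetric metric. To construct and
classify such systems on closed surfaces is Problem 3.1 of
\cite{BMMT}.

In most of the natural examples the potential contains several free
parameters. We take this as a definition. Let $n=3$ or $4$. A linear
space $\mathcal V$ of functions on $M$, containing the constants, is
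\emph{$n$-admissible} if every $T+V$, $V\in\mathcal V$, has an
integral
$$
 F_3+F_1^V\quad (n=3),\qquad F_4+F_2^V+F_0^V\quad (n=4).
$$
Here the lower index is the degree of homogeneity, $F_n$ is
independent of $V$ and is not divisible by $T$, and $F_{n-2}^V$ is
linear in $V$. Since $\{T,F^V_{n-2}\}+\{V,F_n\}=0$, linearity can
always be arranged unless the geodesic flow has a nontrivial
integral of degree $n-2$. We call $\mathcal V$ \emph{nondegenerate}
if at some point every $(n-2)$-jet is the jet of a function from
$\mathcal V$. For $n=3$ this means just that $\mathcal V$ contains
two functionally independent potentials. For instance, on the sphere
$|\gamma|=1$ the two tops belong to the known nondegenerate families
(see \cite{Y1,Y2})
$$
 \langle 1,\gamma_1,\gamma_2,\gamma_3^{-2}\rangle,\qquad
 \langle 1,\gamma_1,\gamma_2,\gamma_1^2-\gamma_2^2,\gamma_1\gamma_2,
 \gamma_3^{-2}\rangle .
$$
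In this paper we find all nondegenerate families.

Let $f$ be a polynomial of degree three on $\mathbb R^3$ with cubic
part $f_3$, and let $M$ be the regular part of $\{f=0\}$. A covector
$p\in T^*M$ is a vector defined modulo $\nabla f$, so the tangent
vector $\xi=\nabla f\times p$ is well defined.

\begin{theorem}\label{t1}
For any affine functions $\ell,\ell_0$ on $\mathbb R^3$ the
functions
$$
 H=\frac{\frac12\,d^2f(\xi,\xi)+\ell}{\ell_0},\qquad
 F=f_3(\xi)+d\ell(\xi)-H\,d\ell_0(\xi)
$$
Poisson commute on the part of $T^*M$ where $\ell_0\ne0$.
\end{theorem}

The surface $xyz=1$ gives the periodic Toda lattice. For a surface
of revolution, $f=x^2+y^2-P(z)$, one gets
$$
 \tfrac12\,d^2f(\xi,\xi)=4P\,p_z^2+\left(P'^2/P-2P''\right)p_\varphi^2,
$$
which gives the systems of \cite{Val} (see also \cite{Y1}). Taking
$P=z^2(1-z)$ and $\ell_0=z=\cos^2\vartheta$ we obtain the
Goryachev--Chaplygin top
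$$
 H=p_\vartheta^2+\left(3+\frac1{\sin^2\vartheta}\right)p_\varphi^2
 +\sin\vartheta\,(c_1\cos\varphi+c_2\sin\varphi)
 +\frac{c_3}{\cos^2\vartheta}.
$$
All these cubic surfaces are singular in $\mathbb{CP}^3$. For smooth
ones the classical methods of integration do not apply:

\begin{corollary}\label{c1}
Let the closure of $\{f=0\}$ in $\mathbb{CP}^3$ be smooth and let
$\ell_0=1$. Then a generic complex level set of $(H,F)$ is an open
part of the Fano surface of lines on a smooth cubic threefold. It is
not birational to an abelian surface, to a product of curves, or to
the symmetric square of a curve.
\end{corollary}

\begin{theorem}\label{t2}
Let $\mathcal V$ be a nondegenerate 3-admissible family of class
$C^\infty$. Apart from isolated points, every point of nondegeneracy
has a neighbourhood which embeds in a cubic surface
$\{f=0\}\subset\mathbb R^3$ in such a way that
$T=\frac12d^2f(\xi,\xi)$ and all $V\in\mathcal V$ are affine
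functions.
\end{theorem}

For $n=4$ let $f$ be a quartic form on $\mathbb C^3$ without
multiple factors. A generic line meets the curve $f=0$ in four
points $e_k=(1,\sigma_k,\tau_k)$. As the line moves, the point
$$
 \theta=\int^{e_1}(1,\sigma,\tau)\frac{d\sigma}{f_\tau}
 +\int^{e_2}(1,\sigma,\tau)\frac{d\sigma}{f_\tau}
$$
sweeps out a surface $\Theta\subset\mathbb C^3$, called a
\emph{theta surface} \cite{ACSS}. For a smooth curve it is, by
Riemann's theorem, a translate of the zero set of the theta
function. The tangent plane of $\Theta$ contains all $e_k$, and on
it $f=\alpha\beta$, where the quadratic form $\alpha$ vanishes at
$e_1,e_2$ and $\beta$ vanishes at $e_3,e_4$. We denote by $\tr$ the
trace of a quadratic form on the tangent plane with respect to the
second fundamental form of $\Theta$. The square $p^2$ of a covector
is such a quadratic form.

\begin{theorem}\label{t3}
Let $g,g_0$ be constant quadratic forms on $\mathbb C^3$ and let
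$$
 H=\frac{\tr(p^2+g)}{\tr g_0}.
$$
Then on the tangent plane $p^2+g-Hg_0=s\alpha+s'\beta$ for unique
$s,s'$, and $F=ss'$ is a quartic integral of $H$ on $T^*\Theta$.
\end{theorem}

Like Kovalevskaya's integral, $F$ is a product of two quadratic
factors. In the next theorem $P_k$ is the coefficient of degree $k$
of a polynomial $P$, and the branches of the square roots are
arbitrary.

\begin{theorem}\label{t4}
Let $\mathcal V$ be a real analytic nondegenerate 4-admissible
family. Then $\dim\mathcal V=6$. Near a generic point, in suitable
complex coordinates, the Hamiltonians $T+V$ are $(K-u)/u_0$, where
$u$ runs through one of the following spaces and $u_0$ is a fixed
element of that space.

\smallskip
{\rm (a)} $K=\tr p^2$ on a theta surface, and $u=\tr g$ with
arbitrary $g$.

\smallskip
{\rm (b)} $K=\sqrt{P(\lambda)}\,p_\lambda^2-\sqrt{P(\mu)}\,p_\mu^2$
with $\deg P\le8$, and
$$
 u=\frac{U(\lambda,\mu)}{\sqrt{P(\lambda)}}
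 -\frac{U(\mu,\lambda)}{\sqrt{P(\mu)}},
$$
$$
 U(\lambda,\mu)=a(\lambda)+\varepsilon\left(
 \frac{P'(\lambda)}{4(\lambda-\mu)}-\frac{P(\lambda)}{(\lambda-\mu)^2}
 -P_8\lambda^6-\frac34P_7\lambda^5\right),
$$
with an arbitrary constant $\varepsilon$ and an arbitrary polynomial
$a$ of degree at most $4$.

\smallskip
{\rm (c)} $K=\sqrt{P(\lambda)}\,p_\lambda^2-\sqrt{Q(\mu)}\,p_\mu^2$
with $\deg P,\deg Q\le4$, $P_4=Q_4$, and
$$
 u=\frac{a(\lambda)+\varepsilon(\mu P'(\lambda)+Q_3\lambda^3)}{\sqrt{P(\lambda)}}
 -\frac{b(\mu)+\varepsilon(\lambda Q'(\mu)+P_3\mu^3)}{\sqrt{Q(\mu)}},
$$
with an arbitrary constant $\varepsilon$ and arbitrary polynomials
$a,b$ of degree at most $2$ such that $a_2=b_2$.

\smallskip
Conversely, all these Hamiltonians have quartic integrals.
\end{theorem}

Thus (a) corresponds to a plane quartic, (b) to the hyperelliptic
curve $z^2=P(\lambda)$, and (c) to two elliptic curves joined at two
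points. In each case the generic curve has arithmetic genus three.
Family (c) is Yehia's master system \cite{Y2}. When $P$ is a square,
(b) is of Inozemtsev's type \cite{In}. We have not found the general
members of (a) and (b), or the systems of Theorem \ref{t1} for
general $f$, in the literature.

Both constructions give global examples.

\begin{theorem}\label{t5}
Let $M\subset\mathbb R^3$ be one of the following.

{\rm (i)} A compact component of a real cubic surface whose closure
in $\mathbb{CP}^3$ is smooth. In this case put $n=3$.

{\rm (ii)} A closed connected surface of positive curvature lying on
the theta surface of a smooth quartic. In this case put $n=4$.

Such surfaces are spheres, and they exist in families with $4$ and
$6$ moduli respectively. Let $H=T+V$ be a real Hamiltonian of
Theorem \ref{t1} or \ref{t3} on $T^*M$, with $T$ positive definite
and $V$ nonconstant. Then $H$ has an analytic integral of degree $n$
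which is not a polynomial in $H$, and every polynomial integral of
smaller degree is a polynomial in $H$. The same holds for the
geodesic flow of $(h-V)\rho$, for all $h$ outside a discrete subset
of $(\max V,\infty)$.
\end{theorem}

The holomorphic invariant of Kolokoltsov (see Section 2) has $2n$
simple zeros for these systems, while for the spheres of revolution
in \cite{Sel,HS,DM,Val} it vanishes only at the two poles.

The classification rests on one observation. For $n=3,4$ the
quasi-linear system consists of two linear equations and a single
quadratic one. On a linear space of solutions the quadratic equation
is an identity between linear forms, and Cartan's lemma turns it
into a linear system of finite type. This linear system describes a
surface in three-space. For $n=4$ we recognize the surface by Lie's
theorem on double translation surfaces.

Two earlier ideas are close to Theorems \ref{t1} and \ref{t2}.
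Ferapontov \cite{Fe} related a class of surfaces containing the
cubics to the stationary Veselov--Novikov equation, whose
dispersionless limit is our system for $n=3$. Up to normalization,
system (\ref{wil}) below is the classical linear system of a cubic
surface which he quotes from Lane. Also, Fano surfaces are known to
be Lagrangian in the variety of lines of a cubic fourfold, see
\cite[\S8.5]{DoM}.

We do not classify degenerate families, in particular isolated
potentials, and we make no claim about the existence problem on the
torus considered in \cite{BM}.

\section{Preparations}

Let $x$ be a complex conformal coordinate, $y=\bar x$, and let $p,q$
be the conjugate momenta. Then $T=pq/u_0$ for a positive function
$u_0$. If $F_n=Ap^n+\dots$ is a homogeneous integral of $T$, the
coefficient of $p^{n+1}$ in $\{T,F_n\}$ gives $A_y=0$. Thus
$A\,\partial_x^n$ is a holomorphic tensor \cite{Kol}. For real $F_n$
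it vanishes identically only if $T$ divides $F_n$. Away from its
zeros we can choose $x$ so that $A=1$.

Put $\mathcal U=u_0\mathcal V$. Our Hamiltonians are $(pq-u)/u_0$
with $u\in\mathcal U$. The next lemma is the coupling-constant
metamorphosis of \cite{HGDR}.

\begin{lemma}\label{l1}
Let $K$ be quadratic in momenta and let $\mathcal U$ be a linear
space of functions. Suppose that for every $u\in\mathcal U$ a
function $F_u$ is conserved on the zero level of the Hamiltonian
$K-u$. Then for $u_0\in\mathcal U$ the function $F_{u+Hu_0}$ is an
integral of $H=(K-u)/u_0$.
\end{lemma}
\begin{proof}
The level $H=h$ is the zero level of $K-(u+hu_0)$, and the two flows
have the same trajectories on it.
\end{proof}

\begin{lemma}\label{l2}
Locally, $\mathcal V$ is $n$-admissible with $A=1$ if and only if
there are functions $v$ and $w=\bar v$, depending linearly on
$u\in\mathcal U$, such that
\begin{equation}\label{lin}
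 v_y=u_x,\qquad w_x=u_y,
\end{equation}
and, for $n=3$ and $n=4$ respectively,
\begin{gather}
 u(v_x+w_y)+u_xv+u_yw=0,\label{cub}\\
 u(v_{xx}-w_{yy})+3u_xv_x-3u_yw_y+2u_{xx}v-2u_{yy}w=0.\label{qua}
\end{gather}
The same holds for holomorphic data, with $x,y$ independent and
without the condition $w=\bar v$.
\end{lemma}
\begin{proof}
The identity $\{H,F\}=0$ is polynomial in $p,q$, so we may restrict
it to the complex conic $pq=u$. There the flow is proportional to
$D=q\partial_x+p\partial_y+u_x\partial_p+u_y\partial_q$. Replacing
$pq$ by $u$ we bring the integral to the form
$$
 p^3+q^3-3(vp+wq)\quad\text{or}\quad p^4+q^4-4(vp^2+wq^2)+4Z,
$$
with $v,w$ linear in $u$. On the conic
$D(vp^k)=v_yp^{k+1}+(uv_x+ku_xv)p^{k-1}$. Hence $DF=0$ means
(\ref{lin}) and (\ref{cub}) for $n=3$. For $n=4$ it means
(\ref{lin}) and
$$
 Z_y=uv_x+2u_xv,\qquad Z_x=uw_y+2u_yw,
$$
and (\ref{qua}) is the compatibility condition for $Z$. For the
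converse take $Z$ vanishing at a fixed point, so that it is
quadratic in $u$, and apply Lemma \ref{l1}.
\end{proof}

From now on we regard $u,v,w$ and their derivatives as linear forms
on $\mathcal U$ which depend on the point of $M$. Nondegeneracy says
that the derivatives of $u$ of order at most $n-2$ are linearly
independent forms.

\begin{lemma}[Cartan]\label{l3}
If $\omega_1,\dots,\omega_k$ are independent linear forms and linear
forms $\omega_i'$ satisfy $\sum\omega_i\omega_i'=0$, then
$\omega'=S\omega$ with a skew-symmetric matrix $S$.
\end{lemma}
\begin{proof}
By polarization the $\omega_i'$ vanish on the common kernel of the
$\omega_j$. So $\omega'=S\omega$, and $\omega^TS\omega=0$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

By Lemma \ref{l1} we may take $\ell_0=1$. Let $X$ be the point of
$\mathbb R^3$ and $f''$ the Hessian matrix. The components of $X$
and $\xi$ commute with $f$ on $T^*\mathbb R^3$, so their brackets
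can be computed there. For constant vectors $a,b$ one has
$$
 \{a\cdot X,b\cdot\xi\}=\det(a,b,\nabla f),\qquad
 \{a\cdot\xi,b\cdot\xi\}=\det(a,b,f''\xi).
$$
Indeed, the second bracket is
$d^2f(p\times a,b\times\nabla f)-d^2f(p\times b,a\times\nabla f)$.
Its difference from $d^2f(a\times b,\nabla f\times p)$ is
alternating in the four vectors $a,b,p,\nabla f$, and so vanishes.

Regard $H$ and $F$ as polynomials in $(X,\xi)$. Since $F$ does not
contain $X$,
$$
 \{H,F\}=\det(H_X,F_\xi,\nabla f)+\det(H_\xi,F_\xi,f''\xi).
$$
But $H_X=\frac12d^3f(\xi,\xi,\cdot)+d\ell=F_\xi$ and $H_\xi=f''\xi$.
Both determinants vanish, and the theorem is proved.

\begin{proof}[Proof of Corollary \ref{c1}]
The map $p\mapsto\xi$ identifies $T^*M$ with $TM$. By Taylor's
formula a pair $(X,\xi)$ lies on the level $H=h$, $F=c$ exactly when
$$
 f(X+t\xi)+t^2\bigl(\ell(X+t\xi)-h\bigr)-ct^3=0\quad\text{for all }t.
$$
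This says that the line $t\mapsto(X+t\xi,t)$ lies on the cubic
threefold
$$
 \hat f+t^2(\hat\ell-hX_0)-ct^3=0,
$$
where hats denote homogenization by a variable $X_0$. In this way we
get every line of the threefold which meets $t=0$ in a single point
with $X_0\ne0$. For large $c$, after rescaling $t$, the threefold is
close to the smooth threefold $\hat f=t^3$. So it is smooth for
generic $h,c$.

By \cite{CG} the lines on a smooth cubic threefold form a smooth
irreducible surface with ample canonical class, irregularity $5$,
$p_g=10$ and $c_1^2=45$. Thus it is minimal and of general type. A
product of curves with irregularity $5$ has $p_g\le6$. The symmetric
square of a curve of genus $5$ is minimal and has $c_1^2=44$.
\end{proof}

\section{Proof of Theorem \ref{t2}}

We work near a point where $A\ne0$ and $u,u_x,u_y$ are independent.

\begin{lemma}\label{l4}
There is a nowhere vanishing imaginary function $\beta$ such that
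\begin{equation}\label{vw}
 v=\beta u_y+\tfrac12\beta_yu,\qquad w=-\beta u_x-\tfrac12\beta_xu,
\end{equation}
and all elements of $\mathcal U$ satisfy
\begin{equation}\label{wil}
 \beta u_{xx}+\tfrac32\beta_xu_x+\tfrac12\beta_{xx}u=-u_y,\qquad
 \beta u_{yy}+\tfrac32\beta_yu_y+\tfrac12\beta_{yy}u=u_x.
\end{equation}
The real solutions of {\rm(\ref{wil})} form a four-dimensional
space, on which the forms $u,u_x,u_y,u_{xy}$ are independent.
\end{lemma}
\begin{proof}
Lemma \ref{l3} applied to (\ref{cub}) gives
\begin{equation}\label{skew}
 v_x+w_y=-au_x-bu_y,\qquad v=au+\beta u_y,\qquad w=bu-\beta u_x.
\end{equation}
Since $w=\bar v$, the function $\beta$ is imaginary. Substituting
the last two relations into the first we get
$$
 (2a-\beta_y)u_x+(2b+\beta_x)u_y+(a_x+b_y)u=0,
$$
which gives (\ref{vw}). Now (\ref{lin}) becomes (\ref{wil}). At a
zero of $\beta$ this would contradict the independence of
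$u,u_x,u_y$.

System (\ref{wil}) expresses the derivatives of $(u,u_x,u_y,u_{xy})$
linearly through these four quantities. The only compatibility
condition is $(u_{xxy})_y=(u_{xyy})_x$. In it the coefficient of
$u_{xy}$ is $3(\beta_y/\beta)_x-3(\beta_x/\beta)_y=0$. So it is a
linear relation between $u,u_x,u_y$. It holds on $\mathcal U$, and
therefore it is trivial. Finally, (\ref{wil}) is invariant under
complex conjugation.
\end{proof}

Enlarge $\mathcal U$ to this four-dimensional space and define $v,w$
by (\ref{vw}). Then (\ref{lin}) and (\ref{skew}) still hold. The
form $u$ is now a map into $\mathcal U^*=\mathbb R^4$, and it
defines a surface in $\mathbb{RP}^3$. Its tangent plane is given by
the hyperplane $\Pi=\langle u,u_x,u_y\rangle=\langle u,v,w\rangle$.

\begin{lemma}\label{l5}
There is a cubic form $\hat f$ on $\mathbb R^4$ such that at every
point of our neighbourhood
\begin{equation}\label{fol}
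 \hat f(cu+pv+qw)=p^3+q^3+3cpq\qquad(c\in\mathbb R,\ q=\bar p).
\end{equation}
\end{lemma}
\begin{proof}
On the five-dimensional manifold of triples $(x,c,p)$ consider the
map $\pi=cu+pv+qw$ and the function $\phi=p^3+q^3+3cpq$. Modulo
$\Pi$ we have $d\pi\equiv\beta(p\,dx-q\,dy)u_{xy}$. So for $p\ne0$
the map $\pi$ is a submersion, and its fibres can be parametrized so
that $\dot x=q$, $\dot y=p$. By (\ref{lin}), along a fibre
$$
 0=\dot\pi=\dot c\,u+(p^2+cq)u_x+(q^2+cp)u_y
 +pq(v_x+w_y)+\dot p\,v+\dot q\,w.
$$
Put $Y=(\dot c,p^2+cq,q^2+cp)^T$ and $Y'=(pq,\dot p,\dot q)^T$. By
(\ref{skew}) the last equation says that $Y=SY'$ with a
skew-symmetric $S$. Hence $\dot\phi=3\,Y^TY'=0$. Thus locally
$\phi=\hat f\circ\pi$ for a smooth function $\hat f$ on an open
subset of $\mathbb R^4$.

Take a point $z$ of this subset. Along the fibre $\pi^{-1}(z)$ the
hyperplane $\Pi$ contains $z$ and is not constant. On each of these
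hyperplanes $\hat f$ is a cubic polynomial near $z$. So the quartic
form $d^4\hat f(z)$ vanishes on infinitely many hyperplanes, and is
zero. Therefore $\hat f$ is a polynomial. Then (\ref{fol}) holds for
all $c,p$, and we may replace $\hat f$ by its cubic part.
\end{proof}

By (\ref{fol}) we have $\hat f(u)=0$, so our surface is a cubic. It
remains to compute $T$. The form $d\hat f(u)$ vanishes on $\Pi$, and
(\ref{vw}), (\ref{fol}) give
$$
 d\hat f(u)(u_{xy})=-d^2\hat f(u)(u_x,u_y)=3\beta^{-2}.
$$
By (\ref{wil}) the determinant $\det(u,u_x,u_y,u_{xy})$ is a
constant multiple of $\beta^{-3}$. Hence
$d\hat f(u)=k\beta\det(u,u_x,u_y,\cdot)$ with a real constant
$k\ne0$.

Complete $u_0$ to a basis $u_0,\dots,u_3$ of $\mathcal U$, and put
$X=(u_1,u_2,u_3)/u_0$ and $f(X)=\hat f(1,X)$. All potentials are
affine functions of $X$. We have $\nabla f=k\beta u_0\,X_x\times X_y$,
so $\xi=k\beta u_0(pX_y-qX_x)$. This means that
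$(0,\xi)\equiv k(pv+qw)$ modulo $u$. By (\ref{fol}),
$$
 f(X+t\xi)=3k^2t^2\,pq/u_0+O(t^3).
$$
So $\frac12d^2f(\xi,\xi)=3k^2T$. Multiplying $f$ by $(3k^2)^{-1/3}$
completes the proof of Theorem \ref{t2}.

\section{Proof of Theorem \ref{t3}}

Write the line as $\tau=m\sigma+m'$. On it $f=N r(\sigma)$, where
$N=f(0,1,m)$ and $r=\prod(\sigma-\sigma_k)$. Differentiating
$f(e_k)=0$ we get
\begin{equation}\label{abel}
 dt_k:=\frac{d\sigma_k}{f_\tau(e_k)}
 =-\frac{\sigma_k\,dm+dm'}{N\,r'(\sigma_k)}.
\end{equation}
Since $\sum_k\sigma_k^j/r'(\sigma_k)=0$ for $j\le2$, we obtain
Abel's relation
$$
 d\theta=e_1dt_1+e_2dt_2=-e_3dt_3-e_4dt_4,\qquad e_k=e_k(t_k).
$$
Each of the pairs $(t_1,t_2)$, $(t_3,t_4)$, $(m,m')$ is a coordinate
system on $\Theta$. The last pair is the Gauss map, so the second
fundamental form is nondegenerate. It is diagonal in the first two
systems. Therefore $\alpha$ and $\beta$ form a basis of the
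trace-free forms, which proves the first claim.

Let us renormalize so that $\alpha=(\sigma-\sigma_1)(\sigma-\sigma_2)$
and $\beta=(\sigma-\sigma_3)(\sigma-\sigma_4)$. By Lemma \ref{l1} we
have to show that $ss'/N$ is conserved on the level $\tr(p^2+g)=0$,
where $p^2+g=s\alpha+s'\beta$.

Use the coordinates $t_1,t_2$ with momenta $p_1,p_2$. For $i=1,2$
put $K_i=p_i^2+g(e_i)$ and $\beta_i=\beta(\sigma_i)$. Then
$K_i=s'\beta_i$, and our level is the zero level of the Hamiltonian
$K_1/\beta_1-K_2/\beta_2$. The function $K_i$ depends only on
$t_i,p_i$. So on this level
$$
 \dot K_1=-2p_1\left(K_1\partial_1\beta_1^{-1}
 -K_2\partial_1\beta_2^{-1}\right)
 =K_1\,\dot t_1\,\partial_1\log(\beta_1/\beta_2),
$$
and hence
$$
 \dot s'=-s'\left(\dot t_1\,\partial_1\log\beta_2
 +\dot t_2\,\partial_2\log\beta_1\right).
$$
Put $c_k=f_\tau(e_k)/(Nr'(\sigma_k))$. When $t_2$ is fixed we have
$dm'=-\sigma_2dm$, so (\ref{abel}) gives
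$\partial_1\sigma_j=-c_j(\sigma_j-\sigma_2)\partial_1m$. Therefore
$\partial_1\log\beta_2=-(c_3+c_4)\partial_1m$. Likewise
$\partial_2\log\beta_1=-(c_3+c_4)\partial_2m$. Thus along the
trajectories
$$
 ds'=(c_3+c_4)\,s'\,dm,\qquad ds=(c_1+c_2)\,s\,dm,
$$
the second formula being obtained in the same way from $t_3,t_4$.

By Lagrange interpolation, $N\sum c_k$ is the coefficient of
$\sigma^3$ in $f_\tau(1,\sigma,m\sigma+m')$. This coefficient is
$f_\tau(0,1,m)=dN/dm$. So $ss'/N$ is conserved, and Theorem
\ref{t3} is proved.

\section{Theorem \ref{t4} for the case $\kappa^2\ne1$}

In this section and the next we treat $x,y$ as independent complex
variables and work near a generic point. We first introduce the
function $\kappa$ which separates the two cases.

\begin{lemma}\label{l6}
The forms $u,v,w,u_x,u_y$ are independent. There are functions
$\kappa,b_1,b_2$ such that, with $\delta=1-\kappa^2$,
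\begin{equation}\label{str}
\begin{aligned}
 v_x&=\kappa u_y+b_1(w-\kappa v)+\tfrac12\delta b_2u,&
 \quad\kappa_x&=\delta b_1,\\
 w_y&=\kappa u_x+b_2(v-\kappa w)+\tfrac12\delta b_1u,&
 \quad\kappa_y&=\delta b_2.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{l3} to (\ref{qua}) and the forms
$u,u_x,u_y,u_{xx},u_{yy}$. We get $v\equiv\gamma u_{yy}$ and
$w\equiv\gamma u_{xx}$ modulo $u,u_x,u_y$. Suppose $\gamma$ vanishes
identically. Then the coefficients of $u_{xy}$ and $u_{yy}$ in
$v_y=u_x$ show that $v$ is a multiple of $u$. But then
$u_x\in\langle u,u_y\rangle$, which is false. This proves the first
claim.

Now apply Lemma \ref{l3} to (\ref{qua}) and the forms
$u,u_x,u_y,v,w$. It gives
$$
 v_x=\kappa u_y+a_1v+b_1w+c_1u,\qquad
 w_y=\kappa u_x+a_2w+b_2v+c_2u,
$$
and, modulo $W=\langle u,v,w\rangle$,
\begin{gather*}
 2u_{xx}\equiv-3a_1u_x+3b_2u_y,\qquad
 2u_{yy}\equiv3b_1u_x-3a_2u_y,\\
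 v_{xx}-w_{yy}\equiv-3c_1u_x+3c_2u_y.
\end{gather*}
Differentiating $v_x$ with respect to $y$ we also have
$$
 u_{xx}\equiv\kappa u_{yy}+(a_1+\kappa b_1)u_x+(\kappa_y+c_1)u_y.
$$
The coefficients of $u_x$ give $a_1=-\kappa b_1$, and by symmetry
$a_2=-\kappa b_2$. The coefficients of $u_y$ then give
$\kappa_y+c_1=\frac32\delta b_2$. Computing the coefficient of $u_x$
in $v_{xx}-w_{yy}$ from the formulas for $v_x,w_y$ we get
$c_1-\kappa_y-\delta b_2=-3c_1$. Hence $\kappa_y=2c_1=\delta b_2$.
By symmetry $\kappa_x=2c_2=\delta b_1$.
\end{proof}

Assume in the rest of this section that $\delta\ne0$. Put
$$
 G_{11}=-\frac{2(v-\kappa w)}\delta,\qquad G_{12}=-u,\qquad
 G_{22}=-\frac{2(w-\kappa v)}\delta,
$$
and $(a,b,c,d)=\frac12(\kappa b_1,b_2,b_1,\kappa b_2)$. Then
(\ref{lin}) and (\ref{str}) take the form
\begin{equation}\label{G}
\begin{aligned}
 \tfrac12\partial_xG_{11}&=aG_{11}+bG_{12},&\quad
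 \tfrac12\partial_yG_{11}&=\partial_xG_{12}-aG_{12}-bG_{22},\\
 \tfrac12\partial_yG_{22}&=cG_{12}+dG_{22},&\quad
 \tfrac12\partial_xG_{22}&=\partial_yG_{12}-cG_{11}-dG_{12}.
\end{aligned}
\end{equation}
These are the equations satisfied by
$\theta_x^2,\theta_x\theta_y,\theta_y^2$ when
\begin{equation}\label{th}
 \theta_{xx}=a\theta_x+b\theta_y,\qquad
 \theta_{yy}=c\theta_x+d\theta_y.
\end{equation}

\begin{lemma}\label{l7}
System {\rm(\ref{th})} has a solution $\theta$ with values in
$\mathbb C^3$ such that $\theta_x,\theta_y,\theta_{xy}$ are
independent. Every element of $\mathcal U$ equals
$g(\theta_x,\theta_y)$ for a constant symmetric form $g$.
\end{lemma}
\begin{proof}
For $\phi=(\theta_x,\theta_y,\theta_{xy})^T$ system (\ref{th}) reads
$\phi_x=\Gamma_1\phi$, $\phi_y=\Gamma_2\phi$, where
$$
 \Gamma_1=\begin{pmatrix}a&b&0\\0&0&1\\a_y+bc&b_y+bd&a\end{pmatrix},
 \qquad
 \Gamma_2=\begin{pmatrix}0&0&1\\c&d&0\\c_x+ac&d_x+bc&d\end{pmatrix}.
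$$
By (\ref{str}), $a_y=d_x=-\frac14(\log\delta)_{xy}$. Hence the
curvature
$\Omega=\partial_y\Gamma_1-\partial_x\Gamma_2+[\Gamma_1,\Gamma_2]$
has two zero rows and a third row of the form $(k_1,k_2,0)$.

Put $G_{13}=\frac12\partial_yG_{11}$ and
$G_{23}=\frac12\partial_xG_{22}$. For the symmetric matrix
$G=(G_{ij})$ let
$$
 E=G_x-\Gamma_1G-G\Gamma_1^T,\qquad E'=G_y-\Gamma_2G-G\Gamma_2^T,
$$
where $G_{33}$ is chosen so that $E'_{13}=0$. By (\ref{G}),
$E_{ij}=E'_{ij}=0$ for $i,j\le2$. We have the identity
$$
 (E_y-\Gamma_2E-E\Gamma_2^T)-(E'_x-\Gamma_1E'-E'\Gamma_1^T)
 =-\Omega G-G\Omega^T.
$$
Its entries $11$, $22$, $12$ give $E_{13}=E'_{23}=E_{23}=0$. Then
the entries $13$ and $23$ give
$$
 E_{33}=k_1G_{11}+k_2G_{12},\qquad E'_{33}=-k_1G_{12}-k_2G_{22}.
$$
Modulo $W$ the entry $33$ now reads
$$
 3(k_1G_{13}+k_2G_{23})\equiv-2(k_1G_{13}+k_2G_{23}).
$$
But $G_{13}\equiv-u_x$ and $G_{23}\equiv-u_y$ are independent modulo
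$W$. So $\Omega=0$ and $E=E'=0$. Thus our system has a fundamental
matrix $\Psi$, and $G=-\Psi g\Psi^T$ with constant $g$. The entry
$12$ of this equality is the second claim.
\end{proof}

Since $\dim\mathcal U\ge6$, all forms $g$ occur. By (\ref{th}) the
second fundamental form of the surface $\theta$ is a nonzero
multiple of $dx\,dy$. So $pq$ and $g(\theta_x,\theta_y)$ are, up to
a common factor, the traces in (a).

It remains to identify the surface. Let $\nu$ be one of the two
roots of $\nu^2-2\kappa\nu+1=0$. By (\ref{str}),
$\nu_x=\nu(\kappa-\nu)b_1$ and $\nu_y=(1-\kappa\nu)b_2$. Therefore
(\ref{th}) implies
$$
 \theta_{xx}-\nu\theta_{yy}
 =\frac{\nu_x}{2\nu}\,\theta_x+\frac{\nu_y}2\,\theta_y.
$$
The solutions $t^\pm$ of $t_x=\pm\sqrt\nu\,t_y$ are characteristic
coordinates for this equation, and by differentiation they satisfy
it themselves. So the equation is $\theta_{t^+t^-}=0$. Thus each of
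the two roots represents $\theta$ as a sum of two curves, and the
four tangent directions are distinct.

Lie's theorem states that a nondevelopable analytic surface in
$\mathbb C^3$ with two such representations is a piece of the theta
surface of a quartic without multiple factors (see \cite{Li,ACSS}).
This gives case (a). The converse in this case is Theorem \ref{t3}.

\section{Theorem \ref{t4} for the case $\kappa^2=1$}

Replacing $y$ by $iy$ if necessary, we may assume $\kappa=1$. By
(\ref{lin}) and (\ref{str}),
$$
 (v-w)_x=-b_1(v-w),\qquad (v-w)_y=-b_2(v-w).
$$
Hence $v-w=4\varepsilon R$, where $R$ is a nonvanishing function and
$\varepsilon\ne0$ is a constant linear form on $\mathcal U$.

By (\ref{lin}) we can write $(v,u,w)=(\Phi_{xx},\Phi_{xy},\Phi_{yy})$.
Put $s=x+y$, $t=x-y$, $X=\Phi_{ss}$, $Y=\Phi_{tt}$. Then
$$
 pq=p_s^2-p_t^2,\qquad u=X-Y,\qquad \Phi_{st}=\varepsilon R.
$$
Substituting in (\ref{qua}) and cancelling the factor
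$8\varepsilon$ we obtain the linear equation
\begin{equation}\label{hall}
 RX_{ss}+3R_sX_s+2R_{ss}X=RY_{tt}+3R_tY_t+2R_{tt}Y.
\end{equation}
Its left side equals $\partial_s(R^{-1}\partial_s(R^2X))$, and
similarly for the right side.

Let $k=(\log R)_{st}$. Divide (\ref{hall}) by $R$ and apply
$\partial_s\partial_t-3k$. Since $X_t=\varepsilon R_s$ and
$Y_s=\varepsilon R_t$, the result is
$$
 5R\,(k/R)_s\,X_s\equiv5R\,(k/R)_t\,Y_t
 \quad\text{modulo }X,Y,\varepsilon.
$$
The forms $X,Y,\varepsilon,X_s,Y_t$ span the same space as
$u,v,w,u_x,u_y$, so they are independent. Thus $k/R$ is constant,
which is Liouville's equation for $R$. Up to a constant factor its
solutions are
$$
 R=\lambda'\mu'\qquad\text{and}\qquad
 R=\frac{\lambda'\mu'}{(\lambda-\mu)^2},
$$
where $\lambda=\lambda(s)$ and $\mu=\mu(t)$. Define functions $P,Q$
by $\lambda'^4=P(\lambda)$ and $\mu'^4=Q(\mu)$. Then
$pq=\sqrt P\,p_\lambda^2-\sqrt Q\,p_\mu^2$ and
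$4\lambda'^2\lambda''=P'$.

\smallskip
\emph{Case 1.} Let $R=4\lambda'\mu'$. Then
$\Phi-4\varepsilon\lambda\mu$ is a sum of functions of one variable,
so
$$
 \lambda'^2X=\varepsilon\mu P'+e(\lambda),\qquad
 \mu'^2Y=\varepsilon\lambda Q'+\tilde e(\mu).
$$
Equation (\ref{hall}) becomes
$\varepsilon\mu P'''+e''=\varepsilon\lambda Q'''+\tilde e''$.
Applying $\partial_\lambda\partial_\mu$ we see that $P''''=Q''''$ is
a constant. What remains says that
$e''-6\varepsilon Q_3\lambda=\tilde e''-6\varepsilon P_3\mu$ is a
constant. This is case (c).

\smallskip
\emph{Case 2.} Let $R=\lambda'\mu'/r^2$, where $r=\lambda-\mu$. Then
$\Phi-\varepsilon\log r$ is a sum of functions of one variable, so
$$
 \lambda'^2X=\varepsilon\left(\frac{P'}{4r}-\frac P{r^2}\right)+e(\lambda),
 \qquad
 \mu'^2Y=-\varepsilon\left(\frac{Q'}{4r}+\frac Q{r^2}\right)+\tilde e(\mu).
$$
Equation (\ref{hall}) becomes
$\partial_\lambda^2(r^{-3}\lambda'^2X)=\partial_\mu^2(r^{-3}\mu'^2Y)$.
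With the notation
$$
 [P,Q]_j=\partial_\lambda^j\partial_\mu^j\,
 \frac{P(\lambda)-Q(\mu)}{\lambda-\mu}
$$
it can be written as
\begin{equation}\label{dd}
 \varepsilon\,[P,Q]_3+12\,[e,\tilde e]_2=0.
\end{equation}

\begin{lemma}\label{l8}
One has $[P,Q]_j=0$ if and only if $P$ and $Q$ are the same
polynomial of degree at most $2j$.
\end{lemma}
\begin{proof}
Sufficiency is clear. If $[P,Q]_j=0$, then
$$
 P(\lambda)-Q(\mu)=(\lambda-\mu)\sum_{i<j}
 \bigl(f_i(\lambda)\mu^i+g_i(\mu)\lambda^i\bigr).
$$
Apply $\partial_\lambda^{j+1}$ and compare the powers of $\mu$. We
find that $f_{j-1}$, all $f_{i-1}-\lambda f_i$, and $P-\lambda f_0$
are polynomials of degree at most $j$. So the $f_i$ and $P$ are
polynomials, and $\deg P\le2j$. The same holds for the $g_i$ and
$Q$. Now put $\lambda=\mu$.
\end{proof}

Differentiating $r[P,Q]_0=P-Q$ one sees that any function
$Z=[P,Q]_j$ satisfies
$$
 rZ_{\lambda\mu}=(j+1)(Z_\lambda-Z_\mu).
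$$
By (\ref{dd}) the function $[P,Q]_3$ satisfies this equation both
for $j=3$ and for $j=2$. Hence $[P,Q]_4=0$, and $P=Q$ is a
polynomial of degree at most $8$. Then
$$
 [P,P]_3=36P_7+144P_8(\lambda+\mu)=12\,[e_0,e_0]_2,\qquad
 e_0=P_8\lambda^6+\tfrac34P_7\lambda^5.
$$
By Lemma \ref{l8}, equation (\ref{dd}) now means that
$e=\tilde e=a-\varepsilon e_0$ with $\deg a\le4$. This is case (b).

In both cases the functions found do satisfy (\ref{hall}), and hence
(\ref{lin}) and (\ref{qua}). So the converse follows from Lemma
\ref{l2}. Theorem \ref{t4} is proved.

\section{Proof of Theorem \ref{t5}}

\begin{lemma}\label{l9}
Surfaces of both types exist, with $4$ and $6$ moduli, and they are
spheres of positive curvature.
\end{lemma}
\begin{proof}
Generic small cubic perturbations of $|X|^2-1$ give surfaces of type
(i). They form an open set of cubics, and so have $19-15=4$
projective moduli. Let $M$ be any surface of type (i), and suppose
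that a line has contact of order at least three with it. The line
does not lie on the cubic, since $M$ is a compact component. So it
meets $M$ only once and crosses it there. This is impossible,
because $M$ bounds a compact region. Thus the second fundamental
form is definite. In both cases $M$ is then a sphere by the
Gauss--Bonnet theorem.

For type (ii) take a positive definite $3\times3$ matrix $Y$ and put
$$
 \vartheta(z)=\sum_{k\in\mathbb Z^3}
 (-1)^{k_1+k_2+k_3+k_1k_2+k_2k_3+k_3k_1}
 e^{-\pi k^TYk}\cos(2\pi k\cdot z).
$$
This is the Riemann theta function of the period matrix $B+iY$,
where $B_{jj}=1$ and $B_{jl}=\frac12$ for $j\ne l$. First let
$Y=\eta I$, and put $\vartheta_\pm=\sum_j(\pm1)^je^{-\pi\eta j^2}$.
Sorting $k$ by parity and using Jacobi's product formula we get
$$
 \vartheta(0)=\tfrac12\vartheta_+(3\vartheta_-^2-\vartheta_+^2),\qquad
 \frac{\vartheta_-}{\vartheta_+}
 =\prod_{j\ge1}\tanh^2\frac{\pi\eta(2j-1)}2 .
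$$
So $\vartheta(0)$ vanishes at some $\eta_0$, with positive
derivative in $\eta$. The Hessian of $\vartheta$ at $0$ is scalar by
symmetry, and at $\eta_0$ it is positive, because
$\Delta\vartheta=4\pi\partial_\eta\vartheta$. Therefore, for all $Y$
close to $\eta_0I$ with $\vartheta(0)<0$, the real zero set of
$\vartheta$ contains a small oval of positive curvature.

A principally polarized abelian threefold is either a product or the
Jacobian of a smooth curve \cite{OU}. For a product the theta
divisor is singular, and the Hessian has rank at most two at each
singular point. For a Jacobian the divisor has one singular point if
the curve is hyperelliptic, and is smooth if the curve is a plane
quartic. So for $Y=\eta_0I$ the origin is the only singular point
modulo periods. For nearby $Y$ with $\vartheta(0)\ne0$ the divisor
is therefore smooth, and belongs to a smooth quartic. The six
entries of $Y$ are the moduli.
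\end{proof}

Thus $T$ is positive definite for $\ell_0=1$ or $\ell_0=-1$ in case
(i), and for any positive definite $g_0$ in case (ii). In case (ii)
the square of a linear form, taken as $g$, gives a nonconstant
potential.

\begin{lemma}\label{l10}
The integral $F$ is analytic on all of $T^*M$, and the tensor
$A\,\partial_x^n$ of its leading term has $2n$ zeros, all simple.
\end{lemma}
\begin{proof}
A nonzero holomorphic tensor of this type on the sphere has $2n$
zeros. So for the second claim it suffices to show that $A$ and $A'$
never vanish together. Extend $x,y$ to holomorphic coordinates on
the complex surface. The covector $dx$ satisfies $T(dx)=0$ and
$F_n(dx)=A(x)$.

In case (i) analyticity is clear. Let $X(x,y)$ be the point of the
surface and $\xi$ the vector corresponding to $dx$; it is
proportional to $X_y$. We have $f(X+t\xi)=t^3A(x)$. At a zero of $A$
the line $X+t\xi$ lies on the surface. If also $A'=0$, then
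$X_x+t\xi_x$ is tangent to the surface along this line, and defines
a nonzero holomorphic section of its normal bundle. But the normal
bundle of a line on a smooth cubic surface has degree $-1$.

In case (ii) the theta divisor is the symmetric square of the curve.
So $\alpha$ and $\beta$ can be chosen holomorphic near every point.
The Gauss map is invariant under the involution exchanging
$\{e_1,e_2\}$ and $\{e_3,e_4\}$, and it is locally injective near
$M$. Hence the involution has no fixed points on $M$, that is,
$\alpha$ and $\beta$ are independent there. By continuity they are
trace-free. So $s,s'$ and $F$ are analytic.

Write $dx^2=s\alpha+s'\beta$, so that $A=ss'$. At a zero of $A$ we
may assume by symmetry that $s'=0$ and $s\ne0$. The discriminant of
$\alpha=(dx^2-s'\beta)/s$ is divisible by $s'$. Up to a nonvanishing
factor it equals $(\sigma_1+\sigma_2)^2-4\sigma_1\sigma_2$, where
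$\sigma$ is a local coordinate on the curve. This function has
nonzero differential on the symmetric square. So $ds'\ne0$ and
$A'\ne0$.
\end{proof}

In case (ii) the function $F$ may be complex valued. Its real and
imaginary parts are integrals, and at least one of them has a
leading term not divisible by $T$. It remains to exclude integrals
of smaller degree.

\begin{lemma}\label{l11}
Let $\rho$ be an analytic metric on $S^2$ and $V$ a nonconstant
analytic function. The values of $h$ for which all geodesics of
$\rho_h=(h-V)\rho$ are closed form a discrete subset of
$(\max V,\infty)$.
\end{lemma}
\begin{proof}
If all geodesics of a metric on $S^2$ are closed, then they have a
common length $L$ \cite{GG}, and $L^2=\pi\cdot\mathrm{Area}$
\cite{We}. Put $L(h)=(\pi\,\mathrm{Area}\,\rho_h)^{1/2}$. If our set
had an accumulation point, then by analyticity all geodesics of
$\rho_h$ would close up after length $L(h)$, for every $h>\max V$.

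Consider then the periodic orbits of $H$ of energy $h$ which leave a
maximum point of $V$ in a fixed direction. Their action is
$\sqrt2L(h)$, so their period is $\sqrt2L'(h)$. As $h\to\max V$ the
action tends to a positive limit and the period stays bounded. But
the initial conditions tend to an equilibrium, so the action must
tend to zero. This is a contradiction.
\end{proof}

\begin{lemma}\label{l12}
Let an analytic metric on $S^2$ have a nonclosed geodesic, and a
homogeneous integral $F_n$, possibly complex valued, for which $A$
has a simple zero. Then every polynomial integral of degree less
than $n$ is a polynomial in $T$.
\end{lemma}
\begin{proof}
Otherwise, taking a homogeneous part and dividing by a power of $T$,
we get a real integral $G=Bp^k+\dots$ with $0<k<n$ and
$B\not\equiv0$.

Suppose $\{F_n,G\}\not\equiv0$. Then $G$ and one of
$\mathrm{Re}\,F_n$, $\mathrm{Im}\,F_n$ are independent somewhere on
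the unit cotangent bundle. By Sard's theorem they have a nonempty
regular common level. It consists of circles, and a neighbourhood of
one of them is fibred by closed geodesics. These have the same
length $L$ by the first variation formula. The time $L$ map of the
flow is analytic, so it is the identity everywhere. This contradicts
the assumption.

So $\{F_n,G\}=0$. The coefficient of $p^{n+k-1}$ gives $kA'B=nAB'$.
At a simple zero of $A$ the function $B$ must then vanish to order
$k/n$, which is impossible.
\end{proof}

The metric $\rho_h$ has the homogeneous integral
$\sum_jF_{n-2j}\,(T/(h-V))^j$, with the same $A$ as $F$. So Lemmas
\ref{l10}--\ref{l12} prove the claim about geodesic flows.

Let now $G$ be an integral of $H$ of degree less than $n$. Its even
and odd parts are integrals, and in the same way they give integrals
for $\rho_h$. Hence $G$ is constant on the level $H=h$ for a dense
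set of $h>\max V$, and so for all such $h$. Being a polynomial in
momenta, $G$ is a polynomial in $H$. This finishes the proof of
Theorem \ref{t5}.

\section{Concluding remarks and questions}

1. Lemma \ref{l3} needs enough independent potentials. Which systems
with a cubic or quartic integral do not belong to a nondegenerate
family? It would be especially interesting to know whether there are
such systems on $S^2$ with a nonconstant potential and no integrals
of smaller degree.

2. The Goryachev--Chaplygin sphere is obtained from a nodal cubic
surface by blowing up the node and doubling along the exceptional
circle. One can ask for the full list of singular real cubic
surfaces, and of real curves of genus three, which produce a closed
surface in a similar way.

3. By Corollary \ref{c1} the level sets for a smooth cubic surface
lie in five-dimensional intermediate Jacobians. It would be natural
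to express the action variables of the systems of Theorem \ref{t5}
through periods of cubic threefolds.

\end{document}
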